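\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Favard length and the Cauchy kernel with complex slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an Ahlfors regular planar set of dimension one that is not close to a line in any ball. We prove that the Favard length of its $\delta$-neighbourhood is at most $C\exp(-\frac1{25}\sqrt{\log\log(1/\delta)})$. This extends the Bond--Volberg estimate, known for self-similar sets generated by homotheties of equal ratio, to sets with rotations, with unequal ratios, or with no self-similarity at all. In this generality the previous bound was a negative power of $\log\log\log(1/\delta)$. We also show that a compact set has positive analytic capacity if it carries a probability measure whose projections are in $L\log L$, on average over an arc of directions. Chang and Tolsa required $L^2$. Both proofs combine the symmetrization of the kernels $1/(x_1+\zeta x_2)$ with the maximum principle in $\zeta$.
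\end{abstract}

\maketitle

\section{Introduction}

The problem of estimating the projections of a planar set is classically linked to the study of the Cauchy integral on that set. Write $P_\theta x=x_1\cos\theta+x_2\sin\theta$. The Favard length of a compact set $E\subset\R^2$ is
$$
\Fav(E)=\int_0^\pi|P_\theta E|\,d\theta .
$$
By Besicovitch's projection theorem it vanishes when $E$ has finite length and is purely unrectifiable. The $\delta$-neighbourhoods $E(\delta)$ then satisfy $\Fav(E(\delta))\to0$, and the Buffon needle problem asks for the rate. For Ahlfors regular sets the decay is no faster than $1/\log(1/\delta)$, by Mattila \cite{Ma2}.

Most upper bounds concern the $N$-th generation $E_N$ of a self-similar set, for which $N\simeq\log(1/\delta)$. The first one is due to Peres and Solomyak \cite{PS}. Nazarov, Peres and Volberg \cite{NPV} obtained a negative power of $N$ for the four-corner Cantor set, and such bounds are now known for several special families; see \cite{BLV}. For an arbitrary unrectifiable set of dimension one generated by homotheties of a common ratio, Bond and Volberg \cite{BV} proved
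\begin{equation}\label{BV}
\Fav(E_N)\le Ce^{-c\sqrt{\log N}} .
\end{equation}
The proofs in \cite{NPV,BLV,BV} use that the Fourier transform of the natural measure is an infinite product. This structure is lost once the maps include rotations or have different ratios.

Much less is known without it. Ero\u glu \cite{Er} treated a special class with dense rotations, and Tao \cite{Ta} gave a general bound with an extremely slow rate. D\k abrowski \cite{Dab} proved that an Ahlfors regular set with large Favard length contains a big piece of a Lipschitz graph. For sets that are non-flat at all scales, his theorem gives a negative power of $\log\log\log(1/\delta)$, that is, of $\log\log N$. To the best of our knowledge this is the strongest general estimate available. It leaves open whether \eqref{BV} holds for all self-similar sets, and more broadly for all non-flat regular sets. The first purpose of this paper is to show that it does.

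A related question comes from Vitushkin, who asked whether $\Fav(E)>0$ is equivalent to $\gamma(E)>0$, where $\gamma$ is analytic capacity. The equivalence fails \cite{Ma1,JM}, but it is not known whether $\Fav(E)>0$ implies $\gamma(E)>0$. This holds for sets of finite length, by Calder\'on's theorem \cite{Ca}, and there are quantitative versions under assumptions at all scales \cite{DV,Dab}. For general compact sets, Chang and Tolsa \cite{CT} showed that
\begin{equation}\label{CT}
\gamma(E)\ge c_I\Big(\int_I\|P_\theta\mu\|_{L^2}^2\,d\theta\Big)^{-1}
\end{equation}
for every arc $I$ and every probability measure $\mu$ on $E$. Our second purpose is to replace $L^2$ by any $L^p$ with $p>1$, and even by $L\log L$.

The starting point is the work of Hern\'andez, Mateu and Prat \cite{HMP} on the Calder\'on commutators (see also their sequel \cite{HMP2}). Up to sign, the kernels of these operators are the Taylor coefficients in $\zeta$ of
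\begin{equation}\label{family}
\frac1{(x-y)+\zeta\,(A(x)-A(y))}.
\end{equation}
Following Melnikov and Verdera \cite{Me,MV}, they write an $L^2$ testing norm as a symmetric triple integral. They then estimate it through the slopes of the three chords, with constants that are tracked along the whole family. We apply this scheme to \eqref{family} itself, for every $\zeta$ in the upper half-plane, with a general measure in place of the graph. Symmetrization shows that the testing norm is comparable to the amount of chords whose direction is close to the one determined by $\zeta$. On the other hand the transform is holomorphic in $\zeta$, and as $\zeta$ reaches the real axis it only sees a projection. The maximum principle connects these two facts.

Several other ingredients have precedents. Holomorphic dependence on $\zeta$ goes back to Calder\'on \cite{Ca}, and analytic capacity under holomorphic motions is studied in \cite{PRY}. Bounding curvature by a conical energy is the idea of \cite{CT}. Moving to a place where the good directions are denser is reminiscent of the propagation argument of \cite{Dab}. Section \ref{reduction} is a martingale substitute for the use of self-similarity in \cite{PS,NPV}.

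We do not prove the power law $\Fav(E_N)\le CN^{-c}$ expected for general self-similar sets, nor the remaining implication in Vitushkin's question.

\section{Notation and statement of the main results}

We identify $\R^2$ with $\mathbb C$ and write $x=(x_1,x_2)$ and $\zeta=\xi+i\eta$. For $\eta\ge0$ and a measure $\sigma$, set
$$
L_\zeta x:=x_1+\zeta x_2,\qquad
\CC_\zeta\sigma(x):=\int\frac{d\sigma(y)}{L_\zeta(x-y)} .
$$
If $\eta>0$, then $L_\zeta$ is a real-linear isomorphism of determinant $\eta$, and $\CC_\zeta\sigma(x)$ is the Cauchy transform of the image measure $L_\zeta\sigma$ at the point $L_\zeta x$. If $t=\tan\theta$ is real, then $L_t=P_\theta/\cos\theta$. An absolutely continuous image measure is identified with its density.

\begin{defn}
A compact set $E$ of diameter $1$ is \emph{$A$-regular} if it is the support of a probability measure $\mu$ with
$$
A^{-1}r\le\mu(B(x,r))\le Ar,\qquad x\in E,\quad0<r\le1 .
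$$
It is \emph{$\beta$-non-flat} if, for all such $x,r$ and every line $\ell$, some point of $E\cap B(x,r)$ is at distance at least $\beta r$ from $\ell$.
\end{defn}

\begin{thm}\label{main}
Let $E$ be $A$-regular and $\beta$-non-flat. Then, for $0<\delta<1/10$,
$$
\Fav(E(\delta))\le C\exp\Big(-\frac1{25}\sqrt{\log\log\frac1\delta}\,\Big),
$$
where $C$ depends only on $A$ and $\beta$.
\end{thm}

\begin{cor}\label{selfsimilar}
Let $S_1,\dots,S_q$ be contracting similarities of the plane that satisfy the open set condition and whose ratios add up to $1$. Assume that their attractor $E$ is not contained in a line. Let $B\supset E$ be a disc and let $E_N$ be the union of the discs $S_{j_1}\cdots S_{j_N}(B)$. Then
$$
\Fav(E_N)\le Ce^{-\frac1{25}\sqrt{\log N}},\qquad N\ge1,
$$
with $C$ independent of $N$.
\end{cor}

The next result requires no regularity and no bound on the length of $E$.

\begin{thm}\label{capacity}
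Let $I$ be an arc of directions and let $\mu$ be a probability measure on a compact set $E$, with $P_\theta\mu$ absolutely continuous for almost every $\theta\in I$.
\begin{itemize}
\item[(a)] For $1<p<\infty$,
$$
\gamma(E)\ge c_{I,p}\Big(\int_I\|P_\theta\mu\|_{L^p}^p\,d\theta\Big)^{-1/(p-1)} .
$$
\item[(b)] If $E\subset B(0,1)$, then
$$
\gamma(E)\ge c_I\exp\Big(-C_I\int_I\int_\R P_\theta\mu\,\log^+(P_\theta\mu)\,ds\,d\theta\Big).
$$
\end{itemize}
\end{thm}

For $p=2$, part (a) is \eqref{CT}. Theorem \ref{main} will be deduced from a statement about measures with finitely many scales.

\begin{defn}
A probability measure $\nu$ is a \emph{model measure of depth $n$}, with constant $M\ge2$, if the following hold.
\begin{itemize}
\item[(M1)] $\nu=\sum_j\nu_j$ is a finite sum, where each $\nu_j$ is a positive multiple of area on a disc of radius $2^{-n}$ contained in $B(0,M)$. The density of $\nu$ is at most $M2^n$.
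\item[(M2)] For $x\in\supp\nu$, $2^{-n}\le r\le1$ and every line $\ell$,
$$
\nu\{z\in B(x,r):\dist(z,\ell)\ge r/M\}\ge r/M .
$$
\end{itemize}
A \emph{part} of $\nu$ is a sum of some of the $\nu_j$.
\end{defn}

\begin{prop}\label{model}
Let $\nu$ be a model measure of depth $n\ge n_0(M)$, and put
$$
K:=\exp\big(\tfrac17\sqrt{\log n}\big).
$$
Let $G\subset[-1,1]$ be measurable. Suppose that for every $t\in G$ there is a part $\nu_t$ of $\nu$ such that
$$
\|\nu-\nu_t\|\le n^{-10}\qquad\text{and}\qquad\|L_t\nu_t\|_{L^\infty}\le K .
$$
Then $|G|<1/K$.
\end{prop}

The paper is arranged as follows. Section \ref{reduction} derives Theorem \ref{main} and Corollary \ref{selfsimilar} from Proposition \ref{model}. Section \ref{symm} contains the symmetrization estimates, and Section \ref{maxp} uses them to prove the proposition. Section \ref{cap} proves Theorem \ref{capacity}.

We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ for $X\lesssim Y\lesssim X$. Constants may depend on $A,\beta$ in Section \ref{reduction}, on $M$ in Sections \ref{symm} and \ref{maxp}, and on $I,p$ in Section \ref{cap}. The total variation of $\sigma$ is $\|\sigma\|$.

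\section{Proof of Theorem \ref{main}: reduction to a model measure}\label{reduction}

After a rotation by $\pi/2$ the directions $|\theta-\pi/2|\le\pi/4$ become $|\theta|\le\pi/4$. It is therefore enough to estimate $\int_{-1}^1|L_tE(\delta)|\,dt$, and we may assume that $\delta$ is small. Set
$$
N:=\lfloor\log_2(1/\delta)\rfloor,\qquad n:=\lfloor N^{1/12}\rfloor,\qquad J:=n^{11},
$$
and let $K$ be as in Proposition \ref{model}.

We use David's cubes \cite[Appendix 1]{Da}. These are Borel partitions $\DD_k$ of $E$, $k\ge0$, each refining the previous one, such that every $Q\in\DD_k$ has a centre $x_Q\in E$ with
$$
E\cap B(x_Q,c2^{-k})\subset Q\subset B(x_Q,C2^{-k}).
$$
In particular $\mu(Q)\simeq2^{-k}$.

For $|t|\le1$, choose a maximal family of cubes of $\DD_N$ for which the numbers $L_tx_Q$ are $2^{-N}$-separated, and let $S_t$ be its union. There are finitely many families, so the choice can be made measurably in $t$. Maximality gives $|L_tE(\delta)|\lesssim\mu(S_t)$. Separation gives
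\begin{equation}\label{strip}
\mu\big(S_t\cap L_t^{-1}(\Delta)\big)\lesssim|\Delta|\qquad\text{for intervals $\Delta$ with }|\Delta|\ge2^{-N}.
\end{equation}
Put $\kappa:=\int_{-1}^1\mu(S_t)\,dt$. We will show that $\kappa\lesssim1/K$. This proves the theorem, because $\log n=\frac1{12}\log\log(1/\delta)+O(1)$ and $7\sqrt{12}<25$.

For a cube $R$, write $p_R(t):=\mu(S_t\cap R)/\mu(R)$. The following lemma finds a range of scales in which $S_t$ is evenly spread, for many $t$ at once.

\begin{lem}\label{block}
There are $k\le N-n$, a cube $Q\in\DD_k$ and a set $G\subset[-1,1]$ with $|G|\ge\kappa/4$ such that, for each $t\in G$, the cubes $R\in\DD_{k+n}$ with $R\subset Q$ and $p_R(t)<\kappa/16$ have total measure at most $64\mu(Q)/(J\kappa)$.
\end{lem}

\begin{proof}
Let $b_{t,k}$ be the conditional expectation of $\chi_{S_t}$ with respect to $\DD_k$. Martingale differences are orthogonal and $Jn\le N$, so
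$$
\sum_{j=0}^{J-1}\int_{-1}^1\|b_{t,(j+1)n}-b_{t,jn}\|_{L^2(\mu)}^2\,dt\le\kappa .
$$
Choose $k=jn$ for which the corresponding term is at most $\kappa/J$. For $Q\in\DD_k$, let $V_Q(t)$ be the mean of $|b_{t,k+n}-b_{t,k}|^2$ over $Q$. Then
$$
\sum_{Q\in\DD_k}\mu(Q)\int_{-1}^1\Big(p_Q(t)-\frac J2V_Q(t)\Big)\,dt\ge\frac\kappa2 ,
$$
so the integral is at least $\kappa/2$ for some $Q$. Let $G$ be the set where its integrand is at least $\kappa/8$. Since the integrand is at most $1$, we have $|G|\ge\kappa/4$.

For $t\in G$ we have $p_Q\ge\kappa/8$ and $V_Q\le2p_Q/J$. By Chebyshev's inequality, the cubes $R$ with $p_R<p_Q/2$ fill a proportion of $Q$ which is at most $4V_Q/p_Q^2\le64/(J\kappa)$.
\end{proof}

Apply the map $x\mapsto2^k(x-x_Q)$. To each $R\in\DD_{k+n}$ with $R\subset Q$, assign the mass $\mu(R)/\mu(Q)\simeq2^{-n}$, spread uniformly on the disc of radius $2^{-n}$ centred at the image of $x_R$. Call the resulting measure $\nu$. We check that it is a model measure, with $M$ depending on $A$ and $\beta$.

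The centres are $c2^{-n}$-separated, which gives (M1). For (M2), let $x$ lie in the disc of $R$, and let $C_1$ be a large constant. If $r\le C_12^{-n}$, that disc alone provides the required mass. Otherwise, take an ancestor $R'\subset Q$ of $R$ whose image has size comparable to $r$ and lies in $B(x,r/2)$. Apply non-flatness in a small ball around $x_{R'}$. After rescaling, we obtain a ball of radius comparable to $r$, centred on the set, at distance $\gtrsim r$ from $\ell$, whose intersection with the set lies in $R'$. The discs of the cubes meeting this ball carry mass $\gtrsim r$. If $C_1$ is large, they lie in $B(x,r)$ at distance $\gtrsim r$ from $\ell$.

For $t\in G$, let $\nu_t$ be the part of $\nu$ formed by the cubes with $p_R(t)\ge\kappa/16$. Those of them whose discs meet a given fibre of $L_t$ are contained in $L_t^{-1}(\Delta)$, for an interval $\Delta$ with $|\Delta|=C2^{-k-n}$. By \eqref{strip} their total $\mu$-measure is $\lesssim2^{-k-n}/\kappa$. Hence
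$$
\|L_t\nu_t\|_{L^\infty}\lesssim1/\kappa,\qquad\|\nu-\nu_t\|\le64/(J\kappa).
$$
If $\kappa\ge C_2/K$ with $C_2$ large, then $\|L_t\nu_t\|_{L^\infty}\le K$, $\|\nu-\nu_t\|\le K/J\le n^{-10}$ and $|G|\ge1/K$. This contradicts Proposition \ref{model}, so $\kappa\lesssim1/K$ and Theorem \ref{main} follows.

\begin{proof}[Proof of Corollary \ref{selfsimilar}]
Normalize $E$ to have diameter $1$. It is regular by \cite{Hu}. Every ball $B(x,r)$ with $x\in E$ and $r\le1$ contains a similar copy of $E$ of diameter $\gtrsim r$, and $E$ has positive width in every direction. So $E$ is non-flat. Finally, $E_N\subset E(C\rho^N)$, where $\rho<1$ is the largest ratio.
\end{proof}

\section{Symmetrization and the conical energy}\label{symm}

Let $c(X,Y,Z)$ be the inverse of the circumradius of $X,Y,Z\in\mathbb C$. Melnikov's identity \cite{Me} says that the sum of $\big((X-Y)\overline{(X-Z)}\big)^{-1}$ over the six permutations of the three points equals $c(X,Y,Z)^2$. For $\eta>0$, put
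\begin{equation}\label{czeta}
c_\zeta(x,y,z):=c(L_\zeta x,L_\zeta y,L_\zeta z)
=\frac{2\eta\,|\det(y-x,z-x)|}{|L_\zeta(x-y)|\,|L_\zeta(y-z)|\,|L_\zeta(z-x)|}.
\end{equation}
If $\sigma$ is a positive measure with bounded density and compact support, then symmetrization gives
\begin{equation}\label{sym}
\int|\CC_\zeta\sigma|^2\,d\sigma=\frac16\iiint c_\zeta(x,y,z)^2\,d\sigma(x)\,d\sigma(y)\,d\sigma(z).
\end{equation}
No truncation is needed, since the triple integrals converge absolutely.

In this section and the next, $\nu$, $K$ and $G$ are as in Proposition \ref{model}, and we assume for a contradiction that $|G|\ge1/K$. We take $n$ large. In particular $\log n$, and any given constant, are much smaller than $K$, and any fixed power of $K$ is much smaller than $n^{1/2}$.

Define
$$
\omega(\zeta):=\frac1\pi\int_G\frac{\eta\,dt}{|\zeta-t|^2},\qquad
\Omega:=\{\zeta:\ \eta\ge2^{-n},\ \omega(\zeta)\ge\omega(i)/2\}.
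$$
We have $\omega(i)\ge|G|/(2\pi)$ and $\omega(\zeta)\le|G|/(\pi\dist(\zeta,[-1,1]))$. Thus $\Omega$ is compact and contained in $\{|\zeta|\le5\}$, and
\begin{equation}\label{norms}
\eta|x|/6\le|L_\zeta x|\le6|x|,\qquad\zeta\in\Omega .
\end{equation}
We measure the amount of chords that are nearly collapsed by $L_\zeta$ with the truncated conical energy
$$
m(\zeta):=1+\int\min\Big(\int k_\zeta(x-y)\,d\nu(y),\ n^2\Big)\,d\nu(x),
\qquad k_\zeta(x):=\frac{\eta^2x_2^2}{|L_\zeta x|^3}.
$$
Notice that $k_\zeta(x)\le1/|L_\zeta x|$, and that $m$ is continuous in the upper half-plane.

We have
\begin{equation}\label{mi}
m(i)\gtrsim n .
\end{equation}
Indeed, apply (M2) to the horizontal line through $x$, with the radii $r=(2M)^{-j}\ge2^{-n}$. The sets obtained are disjoint, and each contributes at least $M^{-3}$ to $\int k_i(x-y)\,d\nu(y)$.

\begin{lem}\label{growth}
For each $\zeta\in\Omega$ there is a part $\nu^\zeta$ of $\nu$, with $\|\nu-\nu^\zeta\|\le n^{-10}$, such that for all $x\in B(0,M)$ and $r>0$,
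\begin{align}
\nu^\zeta\{y:|L_\zeta(x-y)|\le r\}&\le20K^2r,\label{g1}\\
\int\frac{d\nu^\zeta(y)}{|L_\zeta(x-y)|}&\le n^2,\label{g2}\\
\int_{|L_\zeta(x-y)|\le2^{-n}}k_\zeta(x-y)\,d\nu^\zeta(y)&\lesssim K^2.\label{g3}
\end{align}
\end{lem}

\begin{proof}
We have $\omega(\zeta)\ge1/(4\pi K)$, while the Poisson measure of $\{|t-\xi|>9K\eta\}$ is at most $2/(9\pi K)$. So some $t\in G$ satisfies $|t-\xi|\le9K\eta$. For this $t$, $|L_tx|\le10K|L_\zeta x|$ for all $x$. Taking $\nu^\zeta:=\nu_t$ gives \eqref{g1}.

By \eqref{g1}, the region $|L_\zeta(x-y)|\ge4^{-n}$ contributes $\lesssim K^2n$ to the integral in \eqref{g2}. By (M1), the remaining region contributes $\lesssim2^n4^{-n}/\eta\le1$. This proves \eqref{g2}.

For $x_2\ne0$ we have $\int_\R k_\zeta(x_1,x_2)\,dx_1=2$. Integrating first along horizontal lines, we get $\int k_\zeta(x-y)\,d\nu_j(y)\lesssim2^n\|\nu_j\|$ for each disc. By \eqref{norms}, a disc that meets the region in \eqref{g3} lies in $\{y:|L_\zeta(x-y)|\le13\cdot2^{-n}\}$. Summing over these discs and using \eqref{g1} gives \eqref{g3}.
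\end{proof}

We can now compare the testing norm in \eqref{sym} with $m(\zeta)$. The lower bound is where non-flatness and the positivity of the symmetrized kernel are essential.

\begin{lem}\label{compare}
Let $\zeta\in\Omega$.
\begin{itemize}
\item[(i)] If $0\le\sigma\le\nu^\zeta$, then $\displaystyle\int|\CC_\zeta\sigma|^2\,d\sigma\lesssim K^2m(\zeta)$.
\item[(ii)] $\displaystyle m(\zeta)\lesssim\int|\CC_\zeta\nu^\zeta|^2\,d\nu^\zeta+K^2$.
\item[(iii)] If $\eta=2^{-n}$, then $m(\zeta)\lesssim K^2$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\mathcal E:=\iint k_\zeta(x-y)\,d\nu^\zeta(x)\,d\nu^\zeta(y)$. By \eqref{g2} the truncation at height $n^2$ does not affect $\mathcal E$. Moreover, the pairs in which at least one point comes from $\nu-\nu^\zeta$ contribute at most $2n^2n^{-10}$ to $m(\zeta)$. Therefore
\begin{equation}\label{Em}
\mathcal E\le m(\zeta)\le\mathcal E+2 .
\end{equation}

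(i) Let $X,Y,Z$ be the images of $x,y,z$ under $L_\zeta$. By symmetry it suffices to integrate in \eqref{sym} over the triples with $|X-Z|\le|X-Y|\le|Y-Z|$. Put $s(V):=|\operatorname{Im}V|/|V|$. The sine of the angle at $X$ is at most $s(X-Y)+s(X-Z)$, so the law of sines gives
$$
c_\zeta(x,y,z)^2\le8\,\frac{s(X-Y)^2+s(X-Z)^2}{|X-Y|^2}.
$$
Integrate the first term in $z$ over $|X-Z|\le|X-Y|$, and the second in $y$ over $|X-Y|\ge|X-Z|$. Since $s(X-Y)^2/|X-Y|=k_\zeta(x-y)$, estimate \eqref{g1} shows that the results are $\lesssim K^2k_\zeta(x-y)$ and $\lesssim K^2k_\zeta(x-z)$. Hence the left side of (i) is $\lesssim K^2\mathcal E$.

(ii) Let $x,y\in\supp\nu$ satisfy $\rho:=|L_\zeta(x-y)|\ge2^{-n}$. Then $\rho\le12M$. Apply (M2) with $r=\min(\rho,1)\simeq\rho$ and the line through $x$ and $y$. We obtain a set of $\nu$-measure $\gtrsim\rho$ of points $z\in B(x,\rho)$ for which
$$
|\det(y-x,z-x)|\gtrsim\rho\,|x-y|\ge\rho\,|x_2-y_2| .
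$$
By \eqref{norms}, the three factors in the denominator of \eqref{czeta} are at most $7\rho$. Thus
$$
\int c_\zeta(x,y,z)^2\,d\nu(z)\gtrsim\rho\,\frac{\eta^2|x_2-y_2|^2}{\rho^4}=k_\zeta(x-y).
$$
Integrating in $x,y$ and using \eqref{g3} for the remaining pairs, we get
$$
\mathcal E\lesssim K^2+\iiint c_\zeta^2\,d\nu^\zeta(x)\,d\nu^\zeta(y)\,d\nu(z).
$$
Now $c_\zeta^2\le4/(|L_\zeta(x-z)|\,|L_\zeta(y-z)|)$. By \eqref{g2}, replacing $d\nu(z)$ by $d\nu^\zeta(z)$ changes the last integral by at most $4n^4n^{-10}$. We conclude by \eqref{sym} and \eqref{Em}.

(iii) Here $k_\zeta(x-y)\lesssim4^{-n}/|L_\zeta(x-y)|^3$. By \eqref{g1}, the pairs with $|L_\zeta(x-y)|\ge2^{-n}$ contribute $\lesssim K^2$ to $\mathcal E$. The others are covered by \eqref{g3}.
\end{proof}

The last ingredient is that $m$ cannot grow much, on average, away from any given point.

\begin{lem}\label{majorant}
For each $\zeta_0=\xi_0+i\eta_0$ with $\eta_0>0$ there is a continuous superharmonic function $u\ge0$ in the upper half-plane such that
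$$
u(\zeta_0)=\log8\qquad\text{and}\qquad\log\frac{m(\zeta)}{m(\zeta_0)}\le u(\zeta).
$$
\end{lem}

\begin{proof}
Factor $k_\zeta=h_\zeta s_\zeta$, where
$$
h_\zeta(x):=\frac{\eta|x_2|}{|L_\zeta x|^2}=\Big|\operatorname{Im}\frac1{L_\zeta x}\Big|,\qquad
s_\zeta(x):=\frac{\eta|x_2|}{|L_\zeta x|}\le1 .
$$
The first factor is harmonic in $\zeta$. Since $|L_{\zeta_0}x|\le|L_\zeta x|+|\zeta-\zeta_0||x_2|$, the second satisfies
$$
s_\zeta(x)\le\frac{\eta+|\zeta-\zeta_0|}{\eta_0}\,s_{\zeta_0}(x)\le q(\zeta)s_{\zeta_0}(x),
\qquad q(\zeta):=\frac{2|\zeta-\overline{\zeta_0}|}{\eta_0}\ge1 .
$$
Define $S(\zeta)$ like $m(\zeta)$, with $h_\zeta s_{\zeta_0}$ in place of $k_\zeta$. Then $S$ is continuous, positive and superharmonic, $S(\zeta_0)=m(\zeta_0)$, and $m\le qS$. Since $\log q$ is harmonic and $q(\zeta_0)=4$, we can take $u:=\log q+\log(1+S/m(\zeta_0))$.
\end{proof}

\section{Proof of Proposition \ref{model}: the maximum principle}\label{maxp}

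Set $a:=20\log K$. Choose a point $\zeta_0$ that maximizes $\omega^am$ on the compact set
$$
\Omega_1:=\{\zeta:\ \eta\ge2^{-n},\ \omega(\zeta)\ge\omega(i)\}\subset\Omega,
$$
and write $\omega_0:=\omega(\zeta_0)$ and $m_0:=m(\zeta_0)$. For large $n$,
$$
a\log(2\pi K)\le21\log^2K=\tfrac37\log n .
$$
Comparing $\zeta_0$ with $i\in\Omega_1$ and using \eqref{mi}, we obtain
\begin{equation}\label{m0}
m_0\ge\omega(i)^am(i)\ge(2\pi K)^{-a}m(i)\ge n^{1/2}.
\end{equation}
By Lemma \ref{compare}(iii), this forces $\operatorname{Im}\zeta_0>2^{-n}$.

We now turn Lemma \ref{compare} into a subharmonic function. We average a logarithm, so that the small mass omitted from $\nu^\zeta$ has no effect.

\begin{lem}\label{subh}
There is a continuous subharmonic function $v$ in the upper half-plane such that
$$
v(\zeta_0)\ge-\log K,\qquad v(\zeta)\le3\log K+\log\frac{m(\zeta)}{m_0}\quad\text{for }\zeta\in\Omega .
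$$
\end{lem}

\begin{proof}
Let $\sigma:=\nu^{\zeta_0}$. By Lemma \ref{compare}(ii) and \eqref{m0}, $\int|\CC_{\zeta_0}\sigma|^2\,d\sigma\gtrsim m_0$. By \eqref{g2}, $|\CC_{\zeta_0}\sigma|\le n^2$ on $\supp\nu$. Splitting $[1,n^2]$ into $O(\log n)$ dyadic ranges, we find $\lambda\in[1,n^2]$ such that
$$
W:=\{x:|\CC_{\zeta_0}\sigma(x)|\ge\lambda\}\qquad\text{satisfies}\qquad\lambda^2\sigma(W)\ge m_0/K .
$$
In particular $\sigma(W)\ge n^{-4}$. Define
$$
v(\zeta):=\log\frac{\sigma(W)}{m_0}+\frac1{\sigma(W)}\int_W\log\big(1+|\CC_\zeta\sigma(x)|^2\big)\,d\sigma(x).
$$
For fixed $x$ the function $\zeta\mapsto\CC_\zeta\sigma(x)$ is holomorphic, so $v$ is subharmonic. It is continuous, and $v(\zeta_0)\ge\log(\lambda^2\sigma(W)/m_0)\ge-\log K$.

Fix $\zeta\in\Omega$, and let $\sigma'$ be the sum of the $\nu_j$ common to $\sigma$ and $\nu^\zeta$. Then $\|\sigma-\sigma'\|\le n^{-10}$, and \eqref{g2} gives
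$$
\int|\CC_\zeta(\sigma-\sigma')|\,d\sigma'\le n^{-8}.
$$
Let $\sigma_1$ be the restriction of $\sigma'$ to the points of $W$ where $|\CC_\zeta(\sigma-\sigma')|\le1$, and put $\sigma_2:=\sigma|_W-\sigma_1$. Then $\|\sigma_2\|\le2n^{-8}$.

By (M1) and \eqref{norms}, $|\CC_\zeta\sigma|\lesssim4^n$. So $\sigma_2$ contributes $\lesssim n^4\cdot n^{-8}\cdot n$ to the average in the definition of $v$. Almost everywhere with respect to $\sigma_1$, we have $1+|\CC_\zeta\sigma|^2\le3+2|\CC_\zeta\sigma'|^2$. By Jensen's inequality and Lemma \ref{compare}(i), the contribution of $\sigma_1$ is at most
$$
\log\Big(3+\frac2{\sigma(W)}\int|\CC_\zeta\sigma'|^2\,d\sigma'\Big)\le\log\frac{CK^2m(\zeta)}{\sigma(W)}.
$$
The upper bound for $v$ follows when $n$ is large.
\end{proof}

Consider the bounded open set
$$
U:=\{\zeta:\ \eta>2^{-n},\ \omega_0/2<\omega(\zeta)<2\omega_0\}.
$$
It contains $\zeta_0$, and $\overline U\subset\Omega$. The harmonic function $h:=(2\omega-\omega_0)/(3\omega_0)$ takes values in $[0,1]$ on $\overline U$, and $h(\zeta_0)=1/3$. With $u$ from Lemma \ref{majorant}, we claim that
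\begin{equation}\label{boundary}
v\le3\log K+u-(a\log2)\,h\qquad\text{on }\partial U .
\end{equation}

Where $\omega=\omega_0/2$ we have $h=0$, and \eqref{boundary} follows from Lemmas \ref{subh} and \ref{majorant}. Where $\omega=2\omega_0$, the choice of $\zeta_0$ gives $m\le2^{-a}m_0$. Where $\eta=2^{-n}$, the same inequality follows from Lemma \ref{compare}(iii) and \eqref{m0}, because $2^a\le K^{14}$. In these last two cases $v\le3\log K-a\log2$, which implies \eqref{boundary} since $u\ge0$ and $h\le1$.

By the maximum principle, \eqref{boundary} also holds at $\zeta_0$. Hence
$$
-\log K\le3\log K+\log8-\frac{20\log2}{3}\log K .
$$
Since $\frac{20}3\log2>4$, this is false for large $n$. Proposition \ref{model} is proved, and with it Theorem \ref{main}.

\begin{rem}
The square root in Theorem \ref{main} comes from the power of $K$ that separates parts (i) and (ii) of Lemma \ref{compare}. It forces the exponent $a$ to be of order $\log K$. We do not know how to avoid this loss.
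\end{rem}

\section{Proof of Theorem \ref{capacity}: the capacity estimates}\label{cap}

Call a measure \emph{atomic} if it is a finite complex combination of point masses. We use the following known results, in which $F$ is a compact set.
\begin{itemize}
\item[(F1)] (Tolsa \cite{To2}.) $\gamma(F)\simeq\sup\|\nu\|$, over the positive measures $\nu$ on $F$ with $\nu(B(x,r))\le r$ for all balls and $\iiint c^2\,d\nu^3\le\|\nu\|$.
\item[(F2)] (Tolsa \cite{To1,To2}; see also \cite{To3}.) If $\sigma$ is atomic, then
$$
\gamma\{|\CC_i\sigma|\ge\lambda\}\lesssim\|\sigma\|/\lambda .
$$
The poles are included in the level set, which is compact.
\item[(F3)] (Loomis \cite{Lo}.) For real $s_j$ and complex $a_j$,
$$
\Big|\Big\{s\in\R:\Big|\sum_j\frac{a_j}{s-s_j}\Big|\ge\lambda\Big\}\Big|\lesssim\frac1\lambda\sum_j|a_j| .
$$
\item[(F4)] If $\gamma(F)<b$, there is an atomic $\sigma$, with no atom in $F$, such that $\|\sigma\|\le2b$ and $|\CC_i\sigma|\ge1/2$ on $F$.
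\end{itemize}
Fact (F4) is Garabedian's duality \cite[Chapter I]{Ga}. Surround $F$ by finitely many analytic curves $\Gamma$ bounding a compact set of capacity less than $b$. There is a function $\psi$, analytic outside and up to $\Gamma$, with $\psi(\infty)=1$ and $\frac1{2\pi}\int_\Gamma|\psi|\,|dz|<b$. Its Cauchy integral has modulus $1$ on $F$, and a Riemann sum gives $\sigma$. We also use that $\gamma$ is continuous under decreasing intersections of compact sets, and that the area of $F$ is at most $\pi\gamma(F)^2$; see \cite{Ga}.

Symmetrization enters through a well-known consequence of (F1). Let $T$ be a linear map with singular values $0<s_1\le s_2$. As in \eqref{czeta}, $T$ multiplies $c$ by at most $s_2/s_1^2$. So if $\nu$ is admissible in (F1) for $F$, then $(s_1^2/s_2)\,T\nu$ is admissible for $TF$. Thus
\begin{equation}\label{affine}
\gamma(TF)\gtrsim\frac{s_1^2}{s_2}\,\gamma(F).
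\end{equation}
Applying this with $T=L_\zeta$, and (F2) to $L_\zeta\sigma$, we obtain
\begin{equation}\label{weak}
\gamma\{|\CC_\zeta\sigma|\ge\lambda\}\lesssim\frac{\|\sigma\|}{\eta^2\lambda},\qquad|\zeta|\le10,\quad\eta>0 .
\end{equation}

We make two reductions. First, shrink $I$ to an arc $[\theta_0-\alpha,\theta_0+\alpha]$ with $\alpha\le\pi/4$, and set
$$
Tx:=\big(P_{\theta_0}x,\ \tfrac1{10}\tan\alpha\,P_{\theta_0+\pi/2}x\big).
$$
Then $L_t\circ T=P_{\theta_0+\varphi}/\cos\varphi$, where $\tan\varphi=\frac t{10}\tan\alpha$. By \eqref{affine} we may replace $E,\mu$ by $TE,T\mu$, and the projections $P_\theta$, $\theta\in I$, by $L_t$, $|t|\le10$.

Second, we may assume that $\mu$ has a bounded density and that $E=\supp\mu$. Indeed, mollifying $\mu$ does not increase the integrals in the theorem, by convexity, and $\gamma(E(\delta))\to\gamma(E)$ for the closed neighbourhoods. The bound on the density will only be used to know that certain quantities are finite.

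Let $\tau$ be harmonic measure at $i$ for the half-disc $D:=\{|\zeta|<10,\ \eta>0\}$. It has a bounded density with respect to arc length, so $\log(1/\eta)$ is $\tau$-integrable on the semicircle. The semicircle has measure
$$
\tau_0=\frac4\pi\arctan\frac1{10}<\frac14 .
$$
If $\sigma$ is atomic and $x$ is not an atom, then $\zeta\mapsto\CC_\zeta\sigma(x)$ is a rational function with no poles in $D$. Hence
\begin{equation}\label{jensen}
\log|\CC_i\sigma(x)|\le\int_{\partial D}\log|\CC_\zeta\sigma(x)|\,d\tau(\zeta),
\end{equation}
and the same holds with $\log^+$. For real $t$ we have $\CC_t\sigma=R_t\circ L_t$, where $R_t$ is a sum as in (F3) with $\sum|a_j|\le\|\sigma\|$.

\begin{proof}[Proof of (a)]
Let $p'=p/(p-1)$, and let $\Lambda$ be the least constant such that
$$
\mu(F)^{p'}\le\Lambda\,\gamma(F)\qquad\text{for all compact sets }F .
$$
It is finite by the area bound. Fix $F$ with $\mu(F)>0$ and take $\sigma$ from (F4) with $b=2\gamma(F)$. For $\tau$-almost every $\zeta\in\partial D$ and all $\lambda>0$,
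$$
\mu\{|\CC_\zeta\sigma|\ge\lambda\}^{p'}\le\frac{B(\zeta)}\lambda,\qquad
B(\zeta):=C\gamma(F)\cdot\begin{cases}\|L_\zeta\mu\|_{L^p}^{p'},&\eta=0,\\ \eta^{-2}\Lambda,&\eta>0.\end{cases}
$$
The first case follows from (F3) and H\"older's inequality, and the second from \eqref{weak}. So the decreasing rearrangement of $|\CC_\zeta\sigma|$ with respect to $\mu$ is at most $B(\zeta)s^{-p'}$, and
$$
\frac1{\mu(F)}\int_F\log|\CC_\zeta\sigma|\,d\mu\le\log\frac{B(\zeta)}{\mu(F)^{p'}}+p' .
$$
Average \eqref{jensen} over $F$, where its left side is at least $-\log2$. This gives
$$
\log\frac{\mu(F)^{p'}}{\gamma(F)}\le C+\tau_0\log\Lambda+p'\int_{-10}^{10}\log\|L_t\mu\|_{L^p}\,d\tau(t).
$$
Take the supremum over $F$, move $\tau_0\log\Lambda$ to the left, and apply Jensen's inequality to the probability measure $\tau/(1-\tau_0)$ on $[-10,10]$. We obtain
$$
\log\Lambda\le C+\frac1{p-1}\log\int_{-10}^{10}\|L_t\mu\|_{L^p}^p\,dt .
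$$
Since $\gamma(E)\ge1/\Lambda$, part (a) follows.
\end{proof}

\begin{proof}[Proof of (b)]
Write $g_t:=L_t\mu$, and set
$$
H:=\int_{-10}^{10}\int_\R g_t\log^+g_t\,ds\,dt,\qquad
\Lambda:=\sup_\sigma\int\log^+|\CC_i\sigma|\,d\mu,
$$
where $\sigma$ runs over the atomic measures with $\|\sigma\|\le1$. Since $\mu$ has a bounded density, $\Lambda<\infty$. Fix such a measure $\sigma$. We estimate $\int\log^+|\CC_\zeta\sigma|\,d\mu$ on the two parts of $\partial D$.

For real $t$, distinguishing whether $|R_t|\le g_t^2$ or not, we have
$$
g_t\log^+|R_t|\le2g_t\log^+g_t+|R_t|^{1/2}\log^+|R_t| .
$$
The support of $g_t$ has bounded length, so (F3) gives
\begin{equation}\label{real}
\int\log^+|\CC_t\sigma|\,d\mu\le2\int_\R g_t\log^+g_t\,ds+C .
\end{equation}

For $\zeta$ on the semicircle and $j\ge1$, let $F_j:=E\cap\{|\CC_\zeta\sigma|\ge e^j\}$. By \eqref{weak} and (F4) there are atomic measures $\sigma_j$ with
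$$
\|\sigma_j\|\le\tfrac12e^{-j/2},\qquad|\CC_i\sigma_j|\gtrsim\eta^2e^{j/2}\quad\text{on }F_j .
$$
Let $\epsilon_1,\dots,\epsilon_J$ be independent and uniformly distributed on the unit circle. Then $\|\sum_j\epsilon_j\sigma_j\|\le1$. By subharmonicity in each variable, the expectation of $\log^+|\sum_j\epsilon_jw_j|$ is at least $\max_j\log^+|w_j|$ for any complex numbers $w_j$. Therefore
$$
\Lambda\ge\int\max_{j\le J}\log^+|\CC_i\sigma_j|\,d\mu
\ge\frac12\int\min\big(J,\log^+|\CC_\zeta\sigma|\big)\,d\mu-2\log\frac{10}\eta-C .
$$
Letting $J\to\infty$, we get
\begin{equation}\label{arc}
\int\log^+|\CC_\zeta\sigma|\,d\mu\le2\Lambda+4\log\frac{10}\eta+C .
\end{equation}

Integrate the $\log^+$ form of \eqref{jensen} against $\mu$, insert \eqref{real} and \eqref{arc}, and take the supremum over $\sigma$. The result is $\Lambda\le2\tau_0\Lambda+C(1+H)$. Since $2\tau_0<1/2$, we have $\Lambda\lesssim1+H$. Finally, (F4) with $F=E$ gives $\Lambda\ge\log(1/\gamma(E))-C$, and part (b) follows.
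\end{proof}

\begin{thebibliography}{HMP2}

\bibitem[BLV]{BLV} M. Bond, I. \L aba and A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. 136 (2014).

\bibitem[BV]{BV} M. Bond and A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012).

\bibitem[Ca]{Ca} A. P. Calder\'on, \emph{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. USA 74 (1977).

\bibitem[CT]{CT} A. Chang and X. Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Dab]{Dab} D. D\k abrowski, \emph{Favard length and quantitative rectifiability}, preprint (2024).

\bibitem[DV]{DV} D. D\k abrowski and M. Villa, \emph{Analytic capacity and dimension of sets with plenty of big projections}, preprint (2022).

\bibitem[Da]{Da} G. David, \emph{Wavelets and singular integrals on curves and surfaces}, Lecture Notes in Math. 1465, Springer, 1991.

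\bibitem[Er]{Er} K. I. Ero\u glu, \emph{On planar self-similar sets with a dense set of rotations}, Ann. Acad. Sci. Fenn. Math. 32 (2007).

\bibitem[Ga]{Ga} J. Garnett, \emph{Analytic capacity and measure}, Lecture Notes in Math. 297, Springer, 1972.

\bibitem[HMP]{HMP} J. Hern\'andez, J. Mateu and L. Prat, \emph{$L^2$-boundedness of the $n$-th Calder\'on commutator on Lipschitz graphs}, arXiv:2606.04682.

\bibitem[HMP2]{HMP2} J. Hern\'andez, J. Mateu and L. Prat, \emph{Uniform $L^2$-bounds for the $n$-th Calder\'on commutator on Lipschitz graphs}, arXiv:2610.20489.

\bibitem[Hu]{Hu} J. E. Hutchinson, \emph{Fractals and self-similarity}, Indiana Univ. Math. J. 30 (1981).

\bibitem[JM]{JM} P. W. Jones and T. Murai, \emph{Positive analytic capacity but zero Buffon needle probability}, Pacific J. Math. 133 (1988).

\bibitem[Lo]{Lo} L. H. Loomis, \emph{A note on the Hilbert transform}, Bull. Amer. Math. Soc. 52 (1946).

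\bibitem[Ma1]{Ma1} P. Mattila, \emph{Smooth maps, null-sets for integralgeometric measure and analytic capacity}, Ann. of Math. 123 (1986).

\bibitem[Ma2]{Ma2} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990).

\bibitem[Me]{Me} M. S. Melnikov, \emph{Analytic capacity: a discrete approach and the curvature of measure}, Sb. Math. 186 (1995).

\bibitem[MV]{MV} M. S. Melnikov and J. Verdera, \emph{A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs}, Internat. Math. Res. Notices (1995).

\bibitem[NPV]{NPV} F. Nazarov, Y. Peres and A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, St. Petersburg Math. J. 22 (2011).

\bibitem[PS]{PS} Y. Peres and B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. 204 (2002).

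\bibitem[PRY]{PRY} S. Pouliasis, T. Ransford and M. Younsi, \emph{Analytic capacity and holomorphic motions}, Conform. Geom. Dyn. 23 (2019).

\bibitem[Ta]{Ta} T. Tao, \emph{A quantitative version of the Besicovitch projection theorem via multiscale analysis}, Proc. Lond. Math. Soc. 98 (2009).

\bibitem[To1]{To1} X. Tolsa, \emph{On the analytic capacity $\gamma_+$}, Indiana Univ. Math. J. 51 (2002).

\bibitem[To2]{To2} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003).

\bibitem[To3]{To3} X. Tolsa, \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Progr. Math. 307, Birkh\"auser, 2014.

\end{thebibliography}

\end{document}
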